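\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\rlie}{\mathring{\mathcal{L}}}
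\newcommand{\scal}{\mathrm{Scal}}
\newcommand{\hess}{\mathrm{Hess}}

\begin{document}

\title[A density theorem with Schwarzschild ends]{A density theorem with Schwarzschild ends\\ for asymptotically hyperbolic initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a hyperboloidal end of dimension $n\ge3$ satisfying the dominant energy condition can be changed, arbitrarily far out, into an exact Schwarzschild end without violating this condition. Vacuum data can be kept vacuum. The new energy-momentum is any prescribed timelike vector in the chronological future of the old one. No smallness and no asymptotic expansion is assumed. We also show that any smooth mass aspect function with such an excess of energy-momentum can be realized, and we determine the decay rates $\tau'>n/2$ for which Schwarzschild ends are dense in the weighted H\"older norm: they are those with $\tau'\le n-2$.
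\end{abstract}

\maketitle

\section{Introduction}

A spacelike hypersurface $M$ of dimension $n\geq 3$ in a solution of Einstein's equations inherits a metric $g$ and a second fundamental form $K$. These determine the energy and momentum densities of the matter through the \emph{constraint equations}
\begin{equation}\label{eqConstraints}
2\mu=\scal^g+(\tr^gK)^2-|K|_g^2,\qquad J=\divg^gK-d(\tr^gK).
\end{equation}
The \emph{initial data set} $(M,g,K)$ satisfies the \emph{dominant energy condition} if $\mu\ge|J|_g$, and it is \emph{vacuum} if $\mu=0$ and $J=0$.

Density theorems replace a general end of such a data set by a simple one at a small cost in mass. In the asymptotically Euclidean case, Eichmair, Huang, Lee and Schoen \cite{EHLS} obtain harmonic asymptotics together with a strict dominant energy condition. The gluing theorems of Corvino and Schoen \cite{CS} and Chru\'sciel and Delay \cite{CD03} go further: vacuum data can be made exactly Kerr near infinity while a given compact set is left untouched. Corvino and Huang \cite{CH} extended this to the dominant energy condition. Czimek and Rodnianski \cite{CR}, and then Mao, Oh and Tao \cite{MOT}, showed that the charges of the new end can be prescribed if the energy increases enough.

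This paper concerns \emph{asymptotically hyperbolic}, or hyperboloidal, ends, on which both $g$ and $K$ approach the hyperbolic metric $b=dr^2+\rho^2\sigma$, $\rho=\sinh r$. Such an end has an energy-momentum vector $\bp=(E,P)\in\bR^{1,n}$. Dahl and Sakovich \cite[Theorem~1.1]{DS} proved that data satisfying the dominant energy condition can be approximated by data with Wang's asymptotics, a strict dominant energy condition, and nearly the same $\bp$. Their perturbation is global, costs a derivative, and does not control the mass aspect function. Variants are given in \cite{HKLZ,Tsang}.

Less has been known about exact model ends. For metrics of constant scalar curvature, that is for vacuum data with $K=g$, Chru\'sciel and Delay \cite{CD09} glue to a Kottler end under smallness conditions, under fast decay if $n\ge5$, or under a genericity condition if $n\geq 9$. Martinian \cite{Martinian} has improved the smallness conditions for this type of gluing. Chru\'sciel, Galloway, Nguyen and Paetz \cite{CGNP} reduce the mass aspect of a conformally compact metric to its monopole and dipole parts when $n\ge4$. The closest earlier result is a recent preprint of OpenAI \cite{OAI1}. It treats $n=3$, data with expansions at the critical order $\rho^{-3}$ having smooth coefficients, and future timelike $\bp$. There the end is replaced by an asymptotically Euclidean one which satisfies the dominant energy condition, has nearly the same mass, and loses almost no area. The new end is not asserted to be Schwarzschild or vacuum.

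Our goal is to produce an exact Schwarzschild end in every dimension, assuming only the decay which is customarily used to define $\bp$. For $m\in\bR$ let
\[
g_m=\frac{d\rho^2}{1+\rho^2-2m\rho^{2-n}}+\rho^2\sigma .
\]
The pair $(g_m,g_m)$ is an umbilic slice of the Schwarzschild spacetime and has energy-momentum $(m,0)$. We call an end a \emph{Schwarzschild end} if, after its chart is composed with an isometry of $\bH^n$, the data equal $(g_m,g_m)$ for large $r$. The class $(k,\alpha,\tau)$ in the following theorem is described in Definition~\ref{defEnd}. It requires decay of order $\tau>n/2$ and integrable matter, and it contains the data considered in \cite{DS}. Nothing is assumed about $M$ away from the end.

\begin{theorem}\label{thMain}
Let $(M,g,K)$, $n\ge3$, have an end $\cE$ of class $(k,\alpha,\tau)$ with energy-momentum $\bp$, on which $\mu\ge|J|_g$. Let $\bar\bp\in\bR^{1,n}$ be timelike or zero, and assume that $\bar\bp-\bp$ is future timelike. Then for all $r_1$ and $\varepsilon>0$ there are initial data $(\bar g,\bar K)$ on $M$, of the same class on $\cE$, such that
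\begin{enumerate}[\rm(i)]
\item $(\bar g,\bar K)=(g,K)$ outside $\{r>r_1\}\subset\cE$,
\item $\cE$ is a Schwarzschild end of $(\bar g,\bar K)$ with energy-momentum $\bar\bp$,
\item $\bar\mu\ge|\bar J|_{\bar g}$ on $\cE$, and $\bar g\ge(1-\varepsilon)g$,
\item if $(g,K)$ is vacuum on $\cE$, then so is $(\bar g,\bar K)$.
\end{enumerate}
The new data are smooth if the old data are. Alternatively, the new end can be taken to be the asymptotically Euclidean slice with $\bar K=0$ of the same Schwarzschild spacetime.
\end{theorem}

If $\bp$ is future causal or zero, as in the positive mass theorem \cite{Sakovich,HKLZ}, then $\bar\bp=\bp+(\varepsilon,0)$ is allowed. Thus Schwarzschild ends are dense, both among data satisfying the dominant energy condition and among vacuum data. There is no condition on the angular momentum or the center of mass. The cone of admissible $\bar\bp$ cannot be enlarged in general, since for $(\bH^n,b,b)$ we have $\bp=0$ and the positive mass theorem forces $\bar\bp$ to be future causal or zero.

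Our second result does not restrict the causal character of either vector. For a function $f$ on $S^{n-1}$ set $\bp[f]=\omega_{n-1}^{-1}\int_{S^{n-1}}(1,x)f\,d\mu^\sigma$, where $\omega_{n-1}$ is the volume of the sphere.

\begin{theorem}\label{thAspect}
Let $(M,g,K)$ be as in Theorem~\ref{thMain}, and let $m_*\in C^\infty(S^{n-1})$ be such that $\bp[m_*]-\bp$ is future timelike. For all large $r_1$ there are data $(\bar g,\bar K)$ of the same class which equal $(g,K)$ outside $\{r>r_1\}$, satisfy $\bar\mu>|\bar J|_{\bar g}$ on $\{r>r_1\}$, and for large $r$ have the form
\[
\bar g=b,\qquad \bar K=b+\rho^{-n}m_*\bigl(\rho^2\sigma-(n-1)dr^2\bigr)+O(\rho^{-n-1})
\]
in the original chart. The remainder estimate holds with all derivatives, and the energy-momentum is $\bp[m_*]$.
\end{theorem}

These are Wang's asymptotics, with an exactly hyperbolic metric and a prescribed mass aspect. Applied after \cite[Theorem~3.1]{DS}, the theorem gives \cite[Theorem~1.1]{DS} with no change of chart and no loss of derivatives.

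Finally, we determine in which weighted norms the approximation by Schwarzschild ends is possible.

\begin{theorem}\label{thWeights}
Let $n/2<\tau'<\tau$.
\begin{enumerate}[\rm(a)]
\item If $\tau'\le n-2$, then data satisfying {\rm(i)--(iii)} of Theorem~\ref{thMain} can be chosen with $\|\bar g-g\|_{C^{k,\alpha}_{\tau'}}+\|\bar K-K\|_{C^{k-1,\alpha}_{\tau'}}<\varepsilon$.
\item If $\tau'>n-2$, then there are data on $\bH^n$ of class $(k,\alpha,\tau)$ with $\mu\ge|J|_g$ and $\bp=(1,0)$ which are not the limit in $C^2_{\tau'}\times C^1_{\tau'}$ of any sequence of data with Schwarzschild ends, $\mu_i\geq|J_i|_{g_i}$, and $\bp_i\to\bp$.
\end{enumerate}
\end{theorem}

In particular, Theorem~\ref{thMain} cannot be proved by a small perturbation in these norms when $n=3$ or $n=4$.

The paper is organized as follows. Section~\ref{secPrelim} fixes the definitions. In Section~\ref{secStrict} we make the dominant energy condition strict near infinity by an explicit change of $K$. In Section~\ref{secHyp} we use this to make the metric exactly hyperbolic, at the price of solving one linear equation. Section~\ref{secAspect} redistributes the mass aspect and proves Theorem~\ref{thAspect} and parts (i)--(iii) of Theorem~\ref{thMain}. Part (iv) is proved in Section~\ref{secVacuum}, where we show that any compactly supported matter obeying the strict dominant energy condition can be exchanged for gravitational waves. Theorem~\ref{thWeights} is proved in Section~\ref{secWeights}. Section~\ref{secRemarks} contains an application to the Penrose inequality, and the appendix constructs a solution operator used in Section~\ref{secVacuum}.

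\section{Preliminaries}\label{secPrelim}

\subsection{Asymptotically hyperbolic ends}

As in \cite{DS}, the space $C^{l,\alpha}_\delta$ of tensors on $\bH^n$, or on an exterior region, has the norm $\sup_xe^{\delta r(x)}\|u\|_{C^{l,\alpha}(B_1(x))}$. We fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,0]$, $0<\chi<1$ on $(0,1)$, and $\chi=1$ on $[1,\infty)$.

\begin{definition}\label{defEnd}
Let $k\ge2$, $0<\alpha<1$ and $n/2<\tau\le n$. An \emph{end of class $(k,\alpha,\tau)$} is an open set $\cE\subset M$, identified by a chart with $\{r>r_0\}\subset\bH^n$, such that the sets $\{r\ge r_1\}$, $r_1>r_0$, are closed in $M$ and
\[
e=g-b\in C^{k,\alpha}_\tau,\qquad \eta=K-g\in C^{k-1,\alpha}_\tau,\qquad e^r(|\mu|+|J|_b)\in L^1 .
\]
\end{definition}

We describe the data by $x=(e,\pi)$, where $\pi=\eta-(\tr^b\eta)b$. Then $(\mu,J)=L(x)+\cQ(x)$, where, with all operations taken with respect to $b$,
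\begin{equation}\label{eqL}
L(x)=(L_0,L_1)=\Bigl(\tfrac12\bigl(\divg\divg e-\Delta\tr e+(n-1)\tr e\bigr)-\tr\pi,\ \divg\pi\Bigr).
\end{equation}
The remainder $\cQ$ is a smooth function of the $2$-jet of $e$ and the $1$-jet of $\pi$ which vanishes to second order. So for $x,x'$ in a bounded subset of $C^2_{\tau'}\times C^1_{\tau'}$, $\tau'>0$, and large $r$,
\begin{equation}\label{eqQ}
|\cQ(x)-\cQ(x')|\le C\|x-x'\|_{C^2_{\tau'}\times C^1_{\tau'}}\,\rho^{-2\tau'} .
\end{equation}

Let $\rlie_Yb$ be the trace-free part of $\cL_Yb$, and let $\Delta_LY=\divg\rlie_Yb$. On $\bH^n$,
\begin{equation}\label{eqIso}
\Delta_L:C^{l+2,\alpha}_\delta\to C^{l,\alpha}_\delta\quad\text{is an isomorphism for $l\ge0$, $-1<\delta<n$,}
\end{equation}
see \cite[Theorem~5.9]{Lee} and \cite[Appendix~A]{DS}.

We write $D$ for the covariant derivative of the round metric $\sigma$. A $\rho$-dependent tensor $u$ on $S^{n-1}$ is $O_*(\rho^{-s})$ if $|(\rho\partial_\rho)^iD^lu|_\sigma=O(\rho^{-s})$ for all $i,l$. A tensor $T_0dr^2+\rho(dr\otimes T_1+T_1\otimes dr)+\rho^2T_2$ on $\bH^n$ is $O_*(\rho^{-s})$ if $T_0,T_1,T_2$ are. It then lies in $C^{l,\alpha}_s$ for all $l$. Conversely, a symmetric tensor is $O_*(\rho^{-s})$ if it and all its iterated Lie derivatives along rotations lie in $C^{l,\alpha}_s$ for all $l$, since the rotation fields span $TS^{n-1}$.

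\subsection{The mass functional}

For a function $V$ put
\[
\bU_V=V(\divg e-d\tr e)+(\tr e)dV-(e+2\pi)(\nabla V,\cdot).
\]
The product rule gives
\begin{equation}\label{eqDiv}
\divg\bU_V=2\bigl(VL_0-L_1(\nabla V)\bigr)+\langle(\tr e)b-e-2\pi,\hess V-Vb\rangle .
\end{equation}
Let $\cM_r(V)$ be the outward flux of $\bU_V$ through the sphere of radius $r$, divided by $2(n-1)\omega_{n-1}$. Set $\cM(V)=\lim_{r\to\infty}\cM_r(V)$ when the limit exists. The functions $V_0=\cosh r$ and $V_i=\rho x^i$ satisfy $\hess V=Vb$. For them the limit exists by \eqref{eqQ} and \eqref{eqDiv}, and
\[
\bp=(E,P)=(\cM(V_0),\dots,\cM(V_n)).
\]
This agrees with the mass functional of \cite{DS}, where $\pi$ is defined using $\tr^g$, because the difference is quadratic. Composing the chart with an isometry of $\bH^n$ preserves the class of the end and applies the corresponding Lorentz transformation to $\bp$, see \cite{Michel}.

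From now on we fix numbers
\[
\tfrac n2<\tau'<\tau,\qquad 0<\gamma<\min\{\tfrac13,\,2\tau'-n\}.
\]

\section{Perturbation to strict inequality near infinity}\label{secStrict}

The perturbation in this section changes only $K$ and is supported in an exterior region. For $\rho_0\ge1$ define
\[
\beta(\rho)=\rho^{-n}\int_{\rho_0}^\rho\chi(s-\rho_0)s^{-1-\gamma}\,ds,\qquad
W_g=\beta g+\rho\beta'\,dr\otimes dr,
\]
both extended by zero to $\rho\leq\rho_0$.

\begin{lemma}\label{lemStrict}
Given $C_0$, the following holds for all sufficiently large $\rho_0$. If $\|e\|_{C^1_{\tau'}}+\|\eta\|_{C^0_{\tau'}}\le C_0$ on $\{\rho\ge\rho_0\}$ and $0<t\le1$, then the densities $(\mu_t,J_t)$ of $(g,K+tW_g)$ satisfy
\[
\mu_t-|J_t|_g\ge\mu-|J|_g+t\chi(\rho-\rho_0)\rho^{-n-\gamma}.
\]
Moreover $J_t=J$ wherever $g=b$.
\end{lemma}

\begin{proof}
Write $\chi$ for $\chi(\rho-\rho_0)$ and let $\tilde\beta=\rho\beta'=\tanh r\,\partial_r\beta$. Then $n\beta+\tilde\beta=\chi\rho^{-n-\gamma}$. Since $\chi$ is nondecreasing, $|\beta|+|\tilde\beta|\le C\chi\rho^{-n}$. The constants here and below are independent of $\rho_0$. From \eqref{eqConstraints} and $K=g+\eta$ we get
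\[
\mu_t-\mu=(n-1)t\chi\rho^{-n-\gamma}+O(t\chi\rho^{-n-\tau'}).
\]
In the momentum density the two terms containing $\partial_r\tilde\beta$ cancel for any metric $g$, so
\[
J_t-J=t(1-n)d\beta+t\tilde\beta\bigl(\divg^g(dr\otimes dr)-d|dr|_g^2\bigr).
\]
The last bracket is $(n-1)\coth r\,dr+O(\rho^{-\tau'})$, with no error term if $g=b$. Thus $|J_t-J|_g\le Ct\chi\rho^{-n-\tau'}$, and $J_t=J$ if $g=b$. The lemma follows since $\tau'>\gamma$ and $n-1\ge2$.
\end{proof}

\section{Perturbation to a hyperbolic metric at infinity}\label{secHyp}

We now prove the following result.

\begin{proposition}\label{propHyp}
Let $(M,g,K)$ be as in Theorem~\ref{thMain}. For all large $\rho_0$ and all $\varepsilon>0$ there are $t>0$ and data $(g_1,K_1)$ with these properties.
\begin{enumerate}[\rm(i)]
\item They equal $(g,K)$ outside $\{\rho>\rho_0\}$, and $\mu_1>|J_1|_{g_1}$ on $\{\rho>\rho_0\}$.
\item $\|g_1-g\|_{C^{k,\alpha}_{\tau'}}+\|K_1-K\|_{C^{k-1,\alpha}_{\tau'}}+|\bp_1-\bp|<\varepsilon$.
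\item For large $\rho$ they are smooth and satisfy, for every $\delta<n$,
\[
g_1=b,\quad K_1-b=O_*(\rho^{-\delta}),\quad J_1=0,\quad \mu_1=(n-1)t\rho^{-n-\gamma}+O_*(\rho^{-2\delta}).
\]
\end{enumerate}
They are smooth if $(g,K)$ is.
\end{proposition}

As in \cite{CS,EHLS,DS}, we cut the data off and correct the error with the vector Laplacian. Here we correct only the linear part of the error, on exact hyperbolic space, and we absorb the rest using Lemma~\ref{lemStrict}. This is why no global information about $M$ is needed.

\begin{proof}
Let $x=(e,\pi)$ and $\chi_\lambda=1-\chi(r-\lambda)$. Below, $o(1)$ refers to $\lambda\to\infty$ and is uniform in space. The commutator
\[
(f,X)=\chi_\lambda L(x)-L(\chi_\lambda x)
\]
is supported in $\{\lambda\le r\le\lambda+1\}$ and involves only $e$, $\nabla e$ and $\pi$. Its $C^{k-1,\alpha}_{\tau'}$ norm is therefore $O(e^{-(\tau-\tau')\lambda})$. By \eqref{eqIso} we can solve $\Delta_LY=X+\frac1ndf$ on $\bH^n$. Then $\hat\pi=\rlie_Yb-\frac1nfb$ satisfies $L(0,\hat\pi)=(f,X)$ and tends to zero in $C^{k-1,\alpha}_{\tau'}$. Let $(g_\lambda,K_\lambda)$ be the data given by
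\[
x_\lambda=\chi_\lambda x+\bigl(0,\chi(\rho-\rho_0-1)\hat\pi\bigr).
\]
They equal $(g,K)$ for $\rho\le\rho_0+1$, and $x_\lambda\to x$ in $C^{k,\alpha}_{\tau'}\times C^{k-1,\alpha}_{\tau'}$. Moreover
\begin{equation}\label{eqLlambda}
L(x_\lambda)=\chi_\lambda L(x)+E_\lambda,
\end{equation}
where $E_\lambda=o(1)$ is supported in $\{\rho_0+1\le\rho\le\rho_0+2\}$.

By \eqref{eqQ} we have $\cQ(x_\lambda)-\chi_\lambda\cQ(x)=o(1)\rho^{-2\tau'}$. Since $J=O(\rho^{-\tau})$, we also have $|J|_{g_\lambda}-|J|_g=o(1)\rho^{-2\tau'}$. Consequently
\[
\mu_\lambda-|J_\lambda|_{g_\lambda}\ge\chi_\lambda(\mu-|J|_g)-o(1)\rho^{-2\tau'}\ge-o(1)\rho^{-n-\gamma},
\]
and there is no error term for $\rho\le\rho_0+1$.

The norms of $x_\lambda$ are bounded for large $\lambda$ independently of $\rho_0$, so we may fix any large $\rho_0$ for which Lemma~\ref{lemStrict} applies. We then choose $t$ small, and after that $\lambda$ large. The data $(g_1,K_1)=(g_\lambda,K_\lambda+tW_{g_\lambda})$ satisfy (i) and the norm estimates in (ii).

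To compare the masses, integrate \eqref{eqDiv} outside a fixed sphere in $\{\rho>\rho_0+2\}$. The flux of $x_\lambda$ through that sphere converges to the flux of $x$. The volume integral converges by \eqref{eqLlambda} and dominated convergence, since $e^rL(x)\in L^1$. The term $tW_{g_\lambda}$ changes the energy-momentum by $O(t)$, uniformly in $\lambda$. This proves (ii).

For $r>\lambda+1$ we have $g_1=b$ and $K_1=b+T+tW_b$, where $T=\rlie_Yb$ is trace-free and divergence-free. Hence $J_1=0$ there and, with $\eta=T+tW_b$,
\[
\mu_1=(n-1)t\rho^{-n-\gamma}+\tfrac12\bigl((\tr\eta)^2-|\eta|^2\bigr).
\]
It remains to show that $T=O_*(\rho^{-\delta})$. Let $\mathcal Y$ be the space of smooth $Y'$ with $\Delta_LY'\in C_c^\infty$ which lie in $C^{2,\alpha}_{\delta_0}$ for some $\delta_0>-1$. By existence and uniqueness in \eqref{eqIso}, the elements of $\mathcal Y$ lie in $C^{l,\alpha}_\delta$ for all $l$ and all $\delta<n$. A rotation field $\Omega$ and its covariant derivatives are $O(\rho)$, and $\cL_\Omega$ commutes with $\Delta_L$. Thus $\cL_\Omega\mathcal Y\subset\mathcal Y$. By elliptic regularity $\chi(r-\lambda-2)Y\in\mathcal Y$. So all iterated rotational derivatives of $T$ lie in every $C^{l,\alpha}_\delta$ near infinity, and (iii) follows. Elliptic regularity also gives the last assertion.
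\end{proof}

\section{Initial data sets with prescribed mass aspect}\label{secAspect}

In this section the metric is spherically symmetric and all angular dependence is carried by $K$. We consider
\begin{equation}\label{eqRound}
g=N^2d\rho^2+\rho^2\sigma,\qquad
K=\kappa N^2d\rho^2+N\rho(d\rho\otimes w+w\otimes d\rho)+\rho^2(q\sigma+Z).
\end{equation}
Here $N=N(\rho)>0$. The functions $\kappa,q$, the $1$-form $w$ and the trace-free tensor $Z$ are $\rho$-dependent objects on $S^{n-1}$, and their norms and divergences are taken with $\sigma$. We write $N_b=(1+\rho^2)^{-1/2}$, so that $N=N_b$ means $g=b$. Let $\nu=N^{-1}\partial_\rho$, let $J^T$ be the restriction of $J$ to the spheres, and define $m$, $v$, $j$ by
\begin{equation}\label{eqm}
N^{-2}-\rho^2q^2=1-2m\rho^{2-n},\qquad v=N\rho q,\qquad j=J(\nu).
\end{equation}

Round foliations of this kind go back to Bartnik \cite{Bartnik}. Several devices used below appear for $n=3$ in \cite{OAI1}: the mass identity \eqref{eqHam}, a small increasing addition to $m$, a radial addition to $\kappa$, the inversion of the divergence on trace-free tensors modulo first harmonics, and the bending of the slice. In \cite{OAI1} the mass aspect is carried by the lapse and evolved by the heat flow. We instead move it along the sphere by means of $w$, which brings it to any prescribed value within a bounded region.

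\begin{lemma}\label{lemRound}
The data \eqref{eqRound} satisfy
\begin{align}
\kappa&=\partial_\rho(\rho q)+\tfrac{N}{n-1}(\rho j-\divg w),\label{eqKappa}\\
\mu-vj&=(n-1)\rho^{1-n}\partial_\rho m-v\rho^{-1}\divg w-|w|^2-\tfrac12|Z|^2,\label{eqHam}\\
J^T&=N^{-1}\rho^{1-n}\partial_\rho(\rho^nw)+\divg Z-D\bigl(\kappa+(n-2)q\bigr).\label{eqMom}
\end{align}
\end{lemma}

\begin{proof}
The field $\nu$ is geodesic, and the spheres are umbilic with mean curvature $H=(n-1)/(N\rho)$. We have $\tr K=\kappa+(n-1)q$ and $(\divg K)(\nu)=\nu(\kappa)+H(\kappa-q)+\rho^{-1}\divg w$. Therefore
\[
j=H(\kappa-q)-(n-1)\nu(q)+\rho^{-1}\divg w,
\]
which is \eqref{eqKappa}. The tangential part of $\divg K$ is $(\nu+H)(\rho w)+Dq+\divg Z$, which gives \eqref{eqMom}. Finally,
\begin{align*}
\scal^g&=(n-1)(n-2)\rho^{-2}(1-N^{-2})-(n-1)\rho^{-1}\partial_\rho N^{-2},\\
(\tr K)^2-|K|^2&=2(n-1)\kappa q+(n-1)(n-2)q^2-2|w|^2-|Z|^2 .
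\end{align*}
Inserting \eqref{eqKappa} and \eqref{eqm} in the sum of these two lines yields \eqref{eqHam}.
\end{proof}

We may thus regard $(N,m,w,Z,j)$ as free data. We take $q>0$ from \eqref{eqm} and $\kappa$ from \eqref{eqKappa}. Put
\[
\cA=(n-1)\rho^{1-n}\partial_\rho m-\rho^{-1}\divg w-\tfrac12|Z|^2,\qquad
\cB=N^{-1}\rho^{-n}\partial_\rho(\rho^nw)+\rho^{-1}\divg Z .
\]

\begin{lemma}\label{lemDEC}
Assume that $(2\rho)^{-1}\le N\le\rho^{-1/3}$ and $|\rho N'|\le C_0N$, that $j=j(\rho)\ge0$, and that $m$, $\rho\partial_\rho m$ and $\rho^{n-1}w$ are bounded by $C_0$ in $C^2(S^{n-1})$. Then for large $\rho$
\begin{gather}
|\rho^{-1}J^T-\cB|\le CN\rho^{-n},\label{eqB}\\
\mu-|J|_g\ge\cA-\Bigl(\sqrt{j^2+|\cB|^2}-j\Bigr)-2N^2j-CN\rho^{-n}.\label{eqDEC}
\end{gather}
The constant $C$ and the lower bound for $\rho$ depend only on $C_0$ and $n$.
\end{lemma}

\begin{proof}
We have $v^2=1-N^2(1-2m\rho^{2-n})$. For large $\rho$ it follows that $v\ge\frac12$, $0\le1-v\le2N^2$ and $|\partial_\rho v|\le C/\rho$. Differentiating \eqref{eqm} along the sphere gives $D(\rho q)=v^{-1}N\rho^{2-n}Dm$. Since $Dj=0$, this and \eqref{eqKappa} give $|Dq|+|D\kappa|\le CN\rho^{1-n}$, and \eqref{eqB} follows from \eqref{eqMom}. Hence
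\[
|J|_g=\bigl(j^2+\rho^{-2}|J^T|^2\bigr)^{1/2}\le\sqrt{j^2+|\cB|^2}+CN\rho^{-n}.
\]
By \eqref{eqHam}, $\mu=\cA+j-(1-v)j+(1-v)\rho^{-1}\divg w-|w|^2$. The last two terms are $O(N\rho^{-n})$, which proves \eqref{eqDEC}.
\end{proof}

We also need the flux of such data. If $N=N_b$, then
\[
\bU_V(\nu)=2(n-1)(q-1)\partial_rV-2\rho^{-1}\langle w,DV\rangle,\qquad q^2=1+2m\rho^{-n}.
\]
If in addition $w=o(\rho^{1-n})$ and $m\to m_\infty$ uniformly as $\rho\to\infty$, we conclude that
\begin{equation}\label{eqFlux}
\bp=\bp[m_\infty],\qquad \cM(\rho\varphi)=\omega_{n-1}^{-1}\int_{S^{n-1}}m_\infty\varphi\,d\mu^\sigma\quad\text{for }\varphi\in C^\infty(S^{n-1}).
\end{equation}

The next proposition is the main step. Changing $m$ by a bounded amount at radius $\rho$ calls for $w\sim\rho^{1-n}$, to keep $\cA\geq0$, and then for $Z\sim N^{-1}\rho^{1-n}$, to keep $\cB=0$. The resulting loss $|Z|^2$ has to be smaller than $\rho^{-n}$. For $N=N_b$ this is true when $n\ge5$. In dimensions three and four we first increase $N$, which amounts to bending the slice away from the null cone.

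\begin{proposition}\label{propAspect}
Let $(g_1,K_1)$ and $t$ be as in Proposition~\ref{propHyp}, and set $h(\rho)=-t\rho^{-\gamma}/\gamma$. Let $m_*\in C^\infty(S^{n-1})$ be such that $\bp[m_*]-\bp_1$ is future timelike. For all large $R$ there are data $(g_2,K_2)$ which equal $(g_1,K_1)$ outside $\{\rho>R\}$, and which on $\{\rho\ge R\}$ are smooth, of the form \eqref{eqRound}, and satisfy $\mu_2>|J_2|_{g_2}$ and $g_2\ge b$. For $\rho\ge R^5$ they are given by
\begin{equation}\label{eqTail}
N=N_b,\qquad m=m_*+h,\qquad w=0,\qquad Z=0,\qquad j=0.
\end{equation}
If $n\ge5$, then $g_2=b$ on $\{\rho\geq R\}$, and the $C^{k,\alpha}_{n-2}$ norm of $K_2-b$ on this set tends to zero as $R\to\infty$.
\end{proposition}

\begin{proof}
\emph{The given data.} For large $\rho$ the data $(g_1,K_1)$ have the form \eqref{eqRound} with free data $(N_b,m_0,w_0,Z_0,0)$. Take $\delta=n-\frac14$, so that $w_0$ and $Z_0$ are $O_*(\rho^{-\delta})$. By \eqref{eqHam} and Proposition~\ref{propHyp}(iii), $\partial_\rho m_0=t\rho^{-1-\gamma}+O_*(\rho^{-7/4})$. Thus
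\[
m_0=m_\infty+h+\tilde m,\qquad m_\infty\in C^\infty(S^{n-1}),\qquad\tilde m=O_*(\rho^{-3/4}),
\]
and $\bp_1=\bp[m_\infty]$ by \eqref{eqFlux}.

The vectors $\bp[f]$, with $f$ smooth and positive, form a convex cone whose closure contains all null vectors $(1,x)$. This cone therefore contains every future timelike vector. So we can write
\[
m_*-m_\infty=\varphi_++\varphi,\qquad\varphi_+>0,\qquad\bp[\varphi]=0 .
\]
Since $\varphi$ is orthogonal to the spherical harmonics of degrees $0$ and $1$, we can solve $\Delta_\sigma(\Delta_\sigma+n-1)u=\varphi$. Let $w_1=D(\Delta_\sigma+n-1)u$, and let $Z_1$ be $\frac{n-1}{n-2}$ times the trace-free part of $D^2u$. Because $\divg D^2u=D\Delta_\sigma u+(n-2)Du$, we have
\begin{equation}\label{eqw1}
\divg w_1=\varphi,\qquad\divg Z_1=w_1 .
\end{equation}

\emph{The new data.} Choose $\zeta\in C_c^\infty((1,4);[0,1])$ equal to $1$ on $[2,3]$. If $n\le4$, choose $\vartheta\in C_c^\infty((2,5);[0,1])$ equal to $1$ on $[3,4]$. If $n\ge5$, let $\vartheta=0$. Set
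\[
\chi_1=1-\chi\Bigl(\frac\rho R-2\Bigr),\qquad \psi=\chi\Bigl(\frac{\log\rho}{\log R}-3\Bigr),\qquad\theta=\vartheta\Bigl(\frac{\log\rho}{\log R}\Bigr),
\]
and define on $\{\rho\geq R\}$
\begin{align*}
N&=N_b^{1-\theta}\rho^{-\theta/3},\qquad j=\zeta(\rho/R)\rho^{1-n},\\
m&=m_\infty+h+\chi_1\tilde m+\psi(\varphi_++\varphi),\\
w&=\chi_1w_0+(n-1)\rho^{2-n}\psi'w_1,\\
Z&=\chi_1Z_0-(n-1)N^{-1}\rho^{1-n}(\rho^2\psi')'Z_1 .
\end{align*}
These data equal $(g_1,K_1)$ near $\rho=R$, satisfy $N\ge N_b$, and reduce to \eqref{eqTail} for $\rho\ge R^5$. We have $|\rho^i\psi^{(i)}|+|\rho^i\theta^{(i)}|\le C_i/\log R$ for $i\ge1$, and $\log\rho\le5\log R$ on the support of $\theta$. Hence the hypotheses of Lemma~\ref{lemDEC} hold with $C_0$ independent of $R$. The constants below are also independent of $R$.

\emph{The energy condition.} We estimate the terms of \eqref{eqDEC}. We have $N\rho^{-n}\le\rho^{-n-1/3}$. Since $N=N_b$ on the support of $j$, we also have $N^2j\le\rho^{-n-1}$.

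On $[R,3R]$ the decay of $\tilde m$, $w_0$, $Z_0$ gives $\cA\ge(n-1)t\rho^{-n-\gamma}-C\rho^{-n-3/4}$. On $[R,2R]$ only the radial function $j$ has been changed, so $J^T=0$ still holds and $|\cB|\le C\rho^{-n-1}$ by \eqref{eqB}. On $[2R,3R]$ we have $|\cB|\le C\rho^{-\delta}$ and $j=\rho^{1-n}$, so
\[
\sqrt{j^2+|\cB|^2}-j\le\frac{|\cB|^2}{2j}\le C\rho^{-n-1/2}.
\]

For $\rho\ge3R$ we have $\chi_1=0$, and \eqref{eqw1} gives
\[
\cB=0,\qquad\cA=(n-1)\rho^{1-n}(h'+\psi'\varphi_+)-\tfrac12|Z|^2\ge(n-1)t\rho^{-n-\gamma}-\tfrac12|Z|^2 .
\]
In this range $Z$ vanishes unless $R^3\le\rho\le R^4$, and $|Z|^2\le CN^{-2}\rho^{2-2n}$. This is at most $C\rho^{8/3-2n}$ if $n\le4$ and at most $C\rho^{4-2n}$ if $n\ge5$. In both cases it is at most $C\rho^{-n-1/3}$.

Altogether
\[
\mu_2-|J_2|_{g_2}\ge(n-1)t\rho^{-n-\gamma}-C\rho^{-n-1/3}\qquad\text{for }\rho\geq R,
\]
which is positive for large $R$ because $\gamma<\frac13$.

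Finally, let $n\ge5$. Then $N=N_b$, and uniformly in $R$ we have that $q-1$, $\kappa-1$ and $w$ are $O_*(\rho^{1-n})$, while $Z=O_*(\rho^{-\delta})+(\log R)^{-1}O_*(\rho^{2-n})$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thAspect}]
Apply Proposition~\ref{propHyp} with $\rho_0=\sinh r_1$ and with $\varepsilon$ so small that $\bp[m_*]-\bp_1$ is future timelike. Then apply Proposition~\ref{propAspect}. If $h$ in \eqref{eqTail} is replaced by a function $\tilde h(\rho)$ with $|\tilde h|+|\rho\tilde h'|\le1$, then Lemma~\ref{lemDEC} gives
\[
\mu-|J|_g\ge(n-1)\rho^{1-n}\tilde h'-A\rho^{-n-1}
\]
for large $\rho$, where $A>0$ depends only on $m_*$ and $n$. Choose $R'\geq R^5$ so large that $t\rho^{-1-\gamma}\ge A\rho^{-2}$ for $\rho\ge R'$, and put
\[
\tilde h=(1-\chi_2)h-\chi_2A\rho^{-1},\qquad\chi_2=\chi(\rho/R'-1).
\]
Since $h\le-A\rho^{-1}$ for $\rho\geq R'$, we have $\tilde h'\ge A\rho^{-2}$ there. For large $R'$ we also have $|\tilde h|+|\rho\tilde h'|\le1$, so the strict dominant energy condition is preserved.

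For $\rho\ge2R'$ we have $q=1+m_*\rho^{-n}+O_*(\rho^{-n-1})$ and $\kappa=\partial_\rho(\rho q)$, which is the stated expansion. By Lemma~\ref{lemRound}, $\mu$ and $J$ are $O(\rho^{-n-1})$ with all derivatives. The energy-momentum is given by \eqref{eqFlux}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thMain}, parts {\rm(i)--(iii)}]
After composing the chart with an isometry we may assume that $\bar\bp=(\bar m,0)$. Apply Proposition~\ref{propHyp}, with $\rho_0$ so large that $\{\rho\geq\rho_0\}$ lies in the region $\{r>r_1\}$ of the original chart, and with $\bar\bp-\bp_1$ future timelike. Then apply Proposition~\ref{propAspect} with $m_*=\bar m$.

For $\rho\ge R^5$ the data are spherically symmetric with $j=0$. For such data Lemma~\ref{lemRound} gives $J=0$ and $\mu=(n-1)\rho^{1-n}m'$, whatever the choice of $N$. We replace $h$ by $(1-\chi(\rho/R^5-1))h$. As $h<0<h'$, this gives $\mu>0$ for $R^5\le\rho<2R^5$ and $m=\bar m$ for $\rho\ge2R^5$.

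On $[2R^5,3R^5]$ we interpolate with a cut-off function between $q=(1+2\bar m\rho^{-n})^{1/2}$ and the constant $1$, and we keep $q=1$ afterwards. Here we define $N$ by \eqref{eqm} with $m=\bar m$, and we put $\kappa=(\rho q)'$. The resulting data are vacuum for $\rho\ge2R^5$ and equal $(g_{\bar m},g_{\bar m})$ for $\rho\ge3R^5$. Interpolating to the constant $0$ instead gives the slice with $\bar K=0$.

In both cases $N^2\ge(1-CR^{-5n})N_b^2$ for $\rho\geq 2R^5$. Together with $g_2\ge b=g_1$ on $\{\rho\geq R\}$ and Proposition~\ref{propHyp}(ii), this gives $\bar g\ge(1-\varepsilon)g$ for a suitable choice of the parameters.
\end{proof}

\section{Perturbation to vacuum}\label{secVacuum}

If $(g,K)$ is vacuum on $\cE$, then the data just constructed satisfy the strict dominant energy condition in the annulus $\{\rho_0<\rho<2R^5\}$ and are vacuum on the rest of $\cE$. Part (iv) of Theorem~\ref{thMain} is therefore a consequence of the following local result.

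\begin{proposition}\label{propVacuum}
Let $\Omega\subset\bR^n$, $n\ge3$, be a bounded domain with smooth boundary. Let $(g,K)\in C^{k,\alpha}\times C^{k-1,\alpha}$ be initial data on a neighborhood of $\overline\Omega$ which are vacuum outside $\Omega$ and satisfy $\mu>|J|_g$ in $\Omega$. Then for every $\varepsilon>0$ there are vacuum data $(g',K')$ of the same regularity which equal $(g,K)$ outside $\Omega$ and satisfy $|g'-g|<\varepsilon$. They are smooth if $(g,K)$ is.
\end{proposition}

It is an old idea that high-frequency gravitational waves act as matter, see Burnett \cite{Burnett}. It was implemented for the constraint equations by Touati \cite{Touati}, and it underlies the gluing theorems in \cite{CR,MOT}. We also follow \cite{MOT} in using operators of Bogovski\u{\i} type. The point of Proposition~\ref{propVacuum} is that it is localized and needs neither smallness nor the absence of Killing initial data.

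We use the Landau--Lifshitz type variables $u=(G,\Pi)$, where
\[
G^{ab}=(\det g)g^{ab},\qquad\Pi^{ab}=\sqrt{\det g}\,\bigl(K^{ab}-(\tr K)g^{ab}\bigr).
\]
They determine $(g,K)$, since $\det G=(\det g)^{n-1}$. Put $\partial u=(\partial G,\Pi)$ and $Pu=(\partial_a\partial_bG^{ab},\partial_a\Pi^{ab})$. The second order terms of $\partial_a\partial_bG^{ab}$ are
\[
(\det g)(g^{ab}g^{cd}-g^{ac}g^{bd})\partial_a\partial_bg_{cd},
\]
and these are exactly the second order terms of $-(\det g)\scal^g$. Moreover $\sqrt{\det g}\,J^b=\partial_a\Pi^{ab}+\Gamma^b_{ac}\Pi^{ac}$. Thus the constraints are semilinear in $u$:
\begin{equation}\label{eqSemilinear}
\cC(u):=\bigl(-2(\det g)\mu,\sqrt{\det g}\,J^\sharp\bigr)=Pu+Q_G(\partial u\otimes\partial u),
\end{equation}
where $Q_G$ is a linear map to $\bR^{n+1}$ which depends smoothly on the value of $G$. We call $F=(F^0,\dots,F^n)\in\bR^{n+1}$ \emph{admissible} for $G$ if it has the form $(-2(\det g)\mu,\sqrt{\det g}\,J^\sharp)$ with $\mu>|J|_g$. The admissible vectors form an open convex cone on which $F^0<0$.

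A \emph{wave} is a constant tensor $\Theta=(\xi\otimes A,B)$, where $\xi\ne0$ is a covector and $A^{ab},B^{ab}$ are symmetric with $A^{ab}\xi_b=B^{ab}\xi_b=0$.

\begin{lemma}\label{lemWave}
If $F$ is admissible for the positive definite matrix $G$, then there is a wave $\Theta$ with $Q_G(\Theta\otimes\Theta)=-F$ and $|\Theta|^2\le C|F^0|$. The constant $C$ is locally uniform in $G$.
\end{lemma}

\begin{proof}
All terms of \eqref{eqSemilinear} are covariant under linear changes of coordinates. So we may assume that $G=\delta$ and that $F$ corresponds to $(\mu,J)$ with $J=|J|dx^1$. As $n\ge3$, there is a trace-free symmetric $E$ with $|E|=1$ and $E^{1b}=0$. Consider $u=(\delta+2sx^1E,\,s'E)$. Then $Pu=0$, and $\partial u=\Theta$ is a wave, so $Q_\delta(\Theta\otimes\Theta)$ is the value of $\cC(u)$ at the origin.

The planes $x^1=\mathrm{const}$ are flat, and their induced metrics have determinant one, so they are minimal. At the origin their second fundamental form is $-sE$, and $K=s'E$. Hence $\scal=-s^2$ there. The energy density of $u$ at the origin is thus $-\frac12(s^2+s'^2)$, and its momentum density is $\Gamma^b_{ac}\Pi^{ac}=ss'\delta^b_1$. Since $\mu>|J|$, we can solve $s^2+s'^2=2\mu$ and $ss'=-|J|$.
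\end{proof}

\begin{proof}[Proof of Proposition~\ref{propVacuum}]
Let $u_0=(G_0,\Pi_0)$ be the given data, and let $F=\cC(u_0)$. Let $X$ be the space of $z=(z_G,z_\Pi)\in C^{1,\alpha}\times C^{0,\alpha}(\bR^n)$ supported in $\overline\Omega$. Fix $p<\infty$ with $1-n/p>\alpha$. The operator $S$ of Lemma~\ref{lemS} is then compact from $L^p(\Omega)$ to $X$, and $PS-\mathrm{Id}$ has finite rank.

\emph{Step 1: decomposing the matter into waves.} At each point of $\Omega$ the vector $F$ is a combination with positive coefficients of a basis of admissible vectors. We apply Lemma~\ref{lemWave} to such a basis and use continuity. This gives a locally finite partition of unity $\{\psi_i\}\subset C_c^\infty(\Omega)$ and waves $\Theta_{il}$, $0\le l\le n$, such that on $\supp\psi_i$ the vectors
\[
F_{il}(x)=-Q_{G_0(x)}(\Theta_{il}\otimes\Theta_{il})
\]
form an admissible basis in which $F(x)$ has positive coefficients. Moreover $|\Theta_{il}|^2\le C|F_{il}^0|$ there, with $C$ independent of $i$.

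For a continuous $f:\Omega\to\bR^{n+1}$ write $f=\sum_lc_{il}[f]F_{il}$ on $\supp\psi_i$, and set
\[
\cR[f]=\sum_{i,l}\psi_ic_{il}[f]\,\Theta_{il}\otimes\Theta_{il}.
\]
Then $\cR$ is linear and $Q_{G_0}(\cR[f])=-f$. The tensor $\cR[f]$ is bounded if $f$ has compact support. The tensor $\cR[F]$ is bounded as well, since $\sum_lc_{il}[F]|\Theta_{il}|^2\le C|F^0|$.

\emph{Step 2: the averaged equation.} For small $z\in X$ and a bounded tensor field $\cR$ let
\[
\cN(z;\cR)=Pu_0+Q_{G_0+z_G}\bigl((\partial u_0+\partial z)^{\otimes2}+\cR\bigr).
\]
Then $\cN(0;\cR[F])=0$. Let $\Lambda$ be the derivative of $\cN(\cdot\,;\cR[F])$ at $z=0$. It is bounded from $C^1\times C^0$ to $L^\infty$. So $(P+\Lambda)S$ is a compact perturbation of the identity on $L^p(\Omega)$, and its range is closed and has finite codimension. By density we can choose $f_1,\dots,f_d\in C_c^\infty(\Omega)$ spanning a complement. For $s\in\bR^d$ write $f_s=\sum s_af_a$. Taking a bounded right inverse and composing with $S$, we obtain a compact linear operator $\cG:L^p(\Omega)\to X\times\bR^d$ such that
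\begin{equation}\label{eqG}
\cG f=(z,s)\quad\Longrightarrow\quad z\in S(L^p)\ \text{ and }\ Pz+\Lambda z-f_s=f .
\end{equation}
By Taylor's formula, in $L^\infty$,
\[
\cN(z;\cR[F+f_s])=\Lambda z-f_s+O\bigl(\|(z,s)\|^2\bigr).
\]
Let $\mathbb B$ be the closed ball of radius $\delta$ in $X\times\bR^d$. We fix $\delta$ so small that on $\mathbb B$
\begin{equation}\label{eqThird}
\bigl\|\cG\bigl(\cN(z;\cR[F+f_s])-\Lambda z+f_s\bigr)\bigr\|\le\delta/3
\end{equation}
and $c_{il}[F+f_s]>0$ on $\supp\psi_i$ for all $i,l$. The latter is possible because $f_s$ affects only finitely many $i$.

\emph{Step 3: the oscillations.} We keep finitely many indices $i$ and mollify the functions $(2\psi_ic_{il}[F+f_s])^{1/2}$. This gives amplitudes $a_{il,s}\in C_c^\infty(\Omega)$, continuous in $s$ with all derivatives, for which
\[
\cR_s=\tfrac12\sum a_{il,s}^2\,\Theta_{il}\otimes\Theta_{il}
\]
is as close as we wish to $\cR[F+f_s]$ in $L^p$, uniformly for $|s|\le\delta$. We fix them so that \eqref{eqThird} holds with $\cR_s$ in place of $\cR[F+f_s]$ and $2\delta/3$ in place of $\delta/3$.

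Write $\Theta_{il}=(\xi_{il}\otimes A_{il},B_{il})$. By rescaling $\xi_{il}$ and $A_{il}$ we may assume that the $\xi_{il}$ have distinct lengths. Define
\[
y_{\lambda,s}=\sum a_{il,s}\bigl(\lambda^{-1}\sin(\lambda\xi_{il}\cdot x)A_{il},\ \cos(\lambda\xi_{il}\cdot x)B_{il}\bigr).
\]
Then $\partial y_{\lambda,s}=\sum a_{il,s}\cos(\lambda\xi_{il}\cdot x)\Theta_{il}+O(\lambda^{-1})$. Since $A_{il}$ and $B_{il}$ annihilate $\xi_{il}$, all derivatives in $Py_{\lambda,s}$ fall on the amplitudes. Thus $\partial y_{\lambda,s}$ and $Py_{\lambda,s}$ are uniformly bounded. By the Riemann--Lebesgue lemma they tend weakly to zero as $\lambda\to\infty$, while $(\partial y_{\lambda,s})^{\otimes2}$ tends weakly to $\cR_s$. The first component of $y_{\lambda,s}$ tends to zero uniformly. Now set
\begin{align*}
\cN_\lambda(z,s)&=\cC(u_0+y_{\lambda,s}+z)-Pz\\
&=Pu_0+Py_{\lambda,s}+Q_{G_0+(y_{\lambda,s})_G+z_G}\bigl((\partial u_0+\partial y_{\lambda,s}+\partial z)^{\otimes2}\bigr).
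\end{align*}
The second line makes sense for $z\in C^1\times C^0$.

Give $\mathbb B$ the topology of $C^1\times C^0\times\bR^d$, in which it is compact and convex. If $\lambda_\nu\to\infty$ and $(z_\nu,s_\nu)\to(z,s)$ in $\mathbb B$, then $\cN_{\lambda_\nu}(z_\nu,s_\nu)\to\cN(z;\cR_s)$ weakly in $L^p$. As $\cG$ is compact, it follows that $\cG(\cN_\lambda(z,s)-\cN(z;\cR_s))\to0$ uniformly on $\mathbb B$. So for large $\lambda$ the continuous map
\[
(z,s)\mapsto-\cG\bigl(\cN_\lambda(z,s)-\Lambda z+f_s\bigr)
\]
takes $\mathbb B$ into itself, and it has a fixed point by Schauder's theorem. By \eqref{eqG} this fixed point satisfies $Pz+\cN_\lambda(z,s)=0$ in $\Omega$. Hence $u=u_0+y_{\lambda,s}+z$ is vacuum. It equals $u_0$ outside $\Omega$, and its metric is uniformly close to $g$ if $\delta$ is small and $\lambda$ is large.

\emph{Step 4: regularity.} We have $z=Sf$, where $f$ differs from $Pz=-\cN_\lambda(z,s)$ by an element of $C_c^\infty(\Omega)$. The function $\cN_\lambda(z,s)$ is defined on a neighborhood of $\overline\Omega$ and vanishes outside $\Omega$. If $z\in C^{l+1,\alpha}\times C^{l,\alpha}$ with $0\le l\le k-2$, then $f\in C^{l,\alpha}(\bR^n)$, and so $z\in C^{l+2,\alpha}\times C^{l+1,\alpha}$ by Lemma~\ref{lemS}. Induction on $l$ completes the proof.
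\end{proof}

\section{The range of weights}\label{secWeights}

The obstruction in Theorem~\ref{thWeights}(b) is that the whole mass aspect, and not only $\bp$, passes to the limit. A flux definition of the mass aspect of a metric has been studied by Gicquaud and Sakovich \cite{GS}.

\begin{lemma}\label{lemCont}
Let $\tau'>\max\{n/2,n-2\}$, and let $V=\rho\varphi$ with $\varphi\in C^\infty(S^{n-1})$. Suppose that $x_i\to x$ in $C^2_{\tau'}\times C^1_{\tau'}$ on a fixed exterior region, that all these data satisfy the dominant energy condition and $e^r\mu\in L^1$, and that $E_i\to E$. Then the limits $\cM_i(V)$ and $\cM(V)$ exist, and $\cM_i(V)\to\cM(V)$.
\end{lemma}

\begin{proof}
We have $\hess V-Vb=\rho(D^2\varphi+\varphi\sigma)$, whose $b$-norm is $O(\rho^{-1})$. The last term of \eqref{eqDiv} is thus $O(\rho^{-\tau'-1})$. This is integrable, and the limits exist.

Suppose that a number $a$ and a covector $X$ satisfy $a\ge|X|_b$, and let $\nu=\partial_r$. Then
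\[
\mathfrak e=V_0a-X(\nabla V_0)=\tfrac12e^r(a-X(\nu))+\tfrac12e^{-r}(a+X(\nu))
\]
dominates both $|\rho a-\cosh r\,X(\nu)|$ and the norm of the tangential part of $X$. Hence $|Va-X(\nabla V)|\le(|\varphi|+|D\varphi|)\mathfrak e$.

By \eqref{eqQ} and the dominant energy condition, this applies at large $r$ to $a=L_0+C\rho^{-2\tau'}$ and $X=L_1$, with $C$ independent of $i$. Integrating \eqref{eqDiv} we obtain
\[
|\cM_i(V)-\cM_{i,r}(V)|\le C\bigl(E_i-\cM_{i,r}(V_0)\bigr)+Ce^{-cr},
\]
where $c=\min\{2\tau'-n,\tau'-n+2\}>0$. For fixed $r$ the fluxes $\cM_{i,r}$ converge to $\cM_r$. We let $i\to\infty$ and then $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thWeights}]
(a) Here $n\ge5$. The data $(g_1,K_1)$ are close to $(g,K)$ by Proposition~\ref{propHyp}(ii), and all later changes take place in $\{\rho\ge R\}$. On this set the $C^{k,\alpha}_{\tau'}$ norms of $K_1-b$ and $K_2-b$ tend to zero as $R\to\infty$, by Propositions~\ref{propHyp}(iii) and~\ref{propAspect}. The final changes in $\{\rho\ge R^5\}$ are $O_*(\rho^{-n})$ uniformly in $R$, so they tend to zero as well.

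(b) Let $\varphi\ne0$ be a spherical harmonic of degree two, and let $V=\rho\varphi$. Apply Theorem~\ref{thAspect} to $(\bH^n,b,b)$ with $m_*=1+\varphi$. By \eqref{eqFlux} the resulting data have $\bp=(1,0)$ and $\cM(V)>0$. Suppose that they are the limit of a sequence as in the statement. Then $\cM_i(V)\to\cM(V)$ by Lemma~\ref{lemCont}.

On the other hand, near infinity the $i$th data set is the pullback of $(g_{m_i},g_{m_i})$ by an isometry. Since $\bp_i\to(1,0)$ we have $m_i\to1$, and by rotational symmetry we may take the isometries to converge to the identity. As $\tau'<n$, these pullbacks converge in $C^2_{\tau'}\times C^1_{\tau'}$, on a fixed exterior region, to the Schwarzschild data of mass one. For the latter the flux associated with $V$ vanishes by symmetry. Lemma~\ref{lemCont} now gives $\cM_i(V)\to0$, a contradiction.
\end{proof}

\section{Concluding remarks}\label{secRemarks}

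Theorem~\ref{thMain} transfers inequalities from asymptotically Euclidean to hyperboloidal data. Consider smooth data satisfying the dominant energy condition, with compact weakly outer trapped boundary and with one end whose complement is compact. Let $A_g$ be the infimum of the areas of hypersurfaces enclosing the boundary, assume that $A_g>0$, and put $m(A_g)=\frac12(A_g/\omega_{n-1})^{(n-2)/(n-1)}$.

\begin{corollary}\label{corPenrose}
Assume that, in dimension $n$, the Penrose inequality $m\ge m(A_g)$ holds for all such data which near infinity equal the Schwarzschild slice with $K=0$ and mass $m>0$. Then for all such data with an end of class $(k,\alpha,\tau)$ the vector $\bp$ is future timelike and $\sqrt{E^2-|P|^2}\ge m(A_g)$.
\end{corollary}

\begin{proof}
Let $I^+$ be the open future cone, and let $\bar\bp\in(\bp+I^+)\cap I^+$. Apply the asymptotically Euclidean version of Theorem~\ref{thMain}. The data near the boundary are unchanged, and $A_{\bar g}\ge(1-\varepsilon)^{(n-1)/2}A_g$. Letting $\varepsilon\to0$, we see that $\bar\bp$ lies in the closed set $\Sigma\subset I^+$ of vectors of Lorentzian length at least $m(A_g)$. Thus $(\bp+I^+)\cap I^+$ is nonempty, open, and closed in the connected set $\bp+I^+$. Hence $\bp+I^+\subset\Sigma$, and $\bp\in\Sigma$.
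\end{proof}

\begin{remark}
A proof of the asymptotically Euclidean Penrose inequality in every dimension is presented in the preprint \cite{OAI2}. No result of this paper depends on it. The reduction in Corollary~\ref{corPenrose} is due to \cite{OAI1} in the case where $n=3$, the data have expansions at the critical order, and $\bp$ is assumed to be timelike.
\end{remark}

\begin{remark}
Our data do not satisfy $K=g$ in the transition region, even if the original data do. So the gluing problem of \cite{CD09}, which is posed within the class of constant scalar curvature metrics, is not settled here. We do not treat radiating data with decay $\tau\le n/2$. In the vacuum case we make no claim of closeness in weighted norms, since the waves of Section~\ref{secVacuum} have high frequency.
\end{remark}

\appendix
\section{A solution operator with prescribed support}

Operators of the following kind were introduced into the study of the constraint equations in \cite{MOT}. We derive the version we need from the classical Bogovski\u{\i} operator. All function spaces in this appendix consist of functions on $\bR^n$ supported in $\overline\Omega$.

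\begin{lemma}\label{lemS}
Let $\Omega$ be a bounded domain with smooth boundary, and let $1<p<\infty$. There is a linear operator $S$, taking $\bR^{n+1}$-valued functions to pairs of symmetric tensors, which is bounded as a map
\[
L^p\to W^{2,p}\times W^{1,p}\quad\text{and}\quad C^{l,\alpha}\to C^{l+2,\alpha}\times C^{l+1,\alpha},\quad l\ge0,
\]
and for which $PS-\mathrm{Id}$ takes values in a finite dimensional subspace of $C^\infty_c(\Omega)$.
\end{lemma}

\begin{proof}
Let $U$ be a bounded domain which is starlike with respect to a ball, and let $\theta$ be a smooth function supported in that ball with $\int\theta=1$. The Bogovski\u{\i} operator $B_U$ satisfies $\divg B_Uf=f-\theta\int f$ and preserves the property of being supported in $\overline U$. It is a pseudodifferential operator of order $-1$, so it gains one derivative in Sobolev and H\"older spaces. See \cite[Theorem~3.2, Corollary~3.4 and Remark~3.5]{CM}.

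Cover $\overline\Omega$ by finitely many open sets whose intersections $U_i$ with $\Omega$ are such domains. Let $\phi_i$ be a subordinate smooth partition of unity on $\overline\Omega$, and put $Bf=\sum B_{U_i}(\phi_if)$. Then $\partial_aB^af\equiv f$, where $\equiv$ denotes equality modulo a finite rank operator with values in $C_c^\infty(\Omega)$.

Given $f=(f^0,f^b)$, let $A^{ab}=B^af^b$ and $C^{c,ab}=B^c(A^{ab}-A^{ba})$. Define $Sf=(G,\Pi)$ by
\[
G^{ab}=\tfrac12(B^aB^b+B^bB^a)f^0,\qquad
\Pi^{ab}=\tfrac12(A^{ab}+A^{ba})+\tfrac12\partial_c(C^{a,cb}+C^{b,ca}).
\]
The mapping properties follow from those of $B$, and $\partial_a\partial_bG^{ab}\equiv f^0$. Since $C^{b,ca}$ is antisymmetric in $c$ and $a$,
\[
\partial_a\Pi^{ab}\equiv\tfrac12\partial_a(A^{ab}+A^{ba})+\tfrac12\partial_c(A^{cb}-A^{bc})=\partial_aA^{ab}\equiv f^b.\qedhere
\]
\end{proof}

\end{document}
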